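\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}_{g,0}(X,e)}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mor}{Mor}

\title{Terminal singularities of moduli spaces of curves on hypersurfaces via a vanishing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glas and Hase-Liu proved that the space of degree $e$ maps from smooth genus $g$ curves to a smooth hypersurface of low degree is terminal when $e$ is large in terms of $g$ and the degree. They did so by applying the circle method to its jet schemes. We give a short geometric proof that uses neither tool. It also lowers the required number of variables from exponential to cubic in the degree.
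\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about curves on an arbitrary smooth hypersurface was first proved by counting points over finite fields. Such counts can even detect the type of singularities of a moduli space, but the estimates involved are long. The purpose of this paper is to show that one dimension estimate and one vanishing theorem can take their place.

Let $X\subset\PP^n_\C$ be a smooth hypersurface of degree $d$, and let $\M$ be the stack of degree $e$ maps from smooth projective curves of genus $g$ to $X$. Its expected dimension is
\[
\bar\mu=(n+1)(e+1-g)-(de+1-g)+4g-4.
\]
For $g=0$ and general $X$ with $n\ge d+2$, this space is irreducible of dimension $\bar\mu$ by work of Riedl and Yang \cite{RY}. Browning and Vishe \cite{BV} reached the same conclusion for every smooth $X$, with $n$ exponentially large in $d$, by the circle method. With that method Browning and Sawin \cite{BS} bounded the dimension of the singular locus, and Hase-Liu \cite{HL24} extended irreducibility and the expected dimension to higher genus.

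As for the type of the singularities, Starr \cite{Starr} showed that they are canonical when $g=0$, $n\ge d+e$ and $X$ is general. Glas and Hase-Liu \cite{GHL} showed that they are terminal for every smooth $X$ and every genus, once $n$ has size about $2^dd^3$ and $e$ is large enough. We prove their theorem in the following stronger form.

\begin{thm}\label{thm:main}
Let $X\subset\PP^n_\C$ be a smooth hypersurface of degree $d\ge2$. Let $g\ge0$ and $e\ge\max(1,2g)$ be integers such that
\begin{equation}\label{eq:main}
(n+1)\bigl(e+1-(d+1)g\bigr)>(d^2-1)(de+1-g).
\end{equation}
Then $\M$ is a local complete intersection of pure dimension $\bar\mu$ with at worst terminal singularities.
\end{thm}

Inequality \eqref{eq:main} holds, for example, if
\begin{equation}\label{eq:ranges}
n+1\ge\begin{cases}
d^3-d&\text{and }g=0,\ e\ge1,\\
2(d^3-d)&\text{and }g\ge1,\ e\ge2(d+1)g,\\
7&\text{and }g\ge1,\ e\ge18g-3,\ d=2.
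\end{cases}
\end{equation}
These ranges contain those of \cite{GHL}. To state the latter, put $f(0)=f(1)=0$ and $f(g)=(g+1)/2$ for $g\ge2$.

\begin{cor}[{\cite[Theorem 1]{GHL}}]\label{cor:GHL}
Let $X\subset\PP^n_\C$ be a smooth hypersurface of degree $d$. Suppose that $e>e_0$, with $e_0$ as in Table~\ref{tab:e0}, and that
\[
n+1>\begin{cases}
2^{d-2}d(2d+1)&\text{if }g=0,\ e=1,\ d\ge4,\\
2^{d-1}(d-1)\Bigl(1+\frac{d-1}{2d-1}+\frac{2(d-1)(de+1)}{d}\Bigr)&\text{if }g=0,\ 2\le e\le d-1,\ d\ge3,\\
2^{d-2}(d-1)(4d^2-4d+3)-1&\text{if }g=0,\ e\ge d\ge3,\\
2^{d-2}(d-1)(4d^2-4d+3)&\text{if }g\ge1,\ d\ge2.
\end{cases}
\]
Then the singularities of $\M$ are at worst terminal.
\end{cor}

\begin{table}[ht]\centering
\caption{The threshold $e_0$ in Corollary~\ref{cor:GHL}}\label{tab:e0}
\smallskip
\begin{tabular}{|l|l|l|}
\hline
$g$&$d$&$e_0$\\ \hline\hline
$0$&$\ge3$&$0$\\ \hline
$\ge1$&$\ge3$&$2^{d-2}(d-1)^2\bigl(4d^2g+(4d^3-8d^2+7d-3)f(g)+4d(g-2)-g+4\bigr)$\\
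&&$\qquad-1+(d+1)g+(d-1)^2f(g)$\\ \hline
$\ge1$&$2$&$29g+14f(g)-5$\\ \hline
\end{tabular}
\end{table}

Theorem~\ref{thm:main} also gives terminal singularities throughout the larger range in which \cite[Theorem 2]{GHL} gives canonical ones (Remark~\ref{rem:can}). Irreducibility is not part of any of these statements, and we neither use it nor reprove it.

\subsection*{Outline}
Let $F$ be a form defining $X$. For $d\ge2$ and $e\ge\max(1,2g)$, set
\begin{equation}\label{eq:Nrb}
N=(n+1)(e+1-g),\qquad r=de+1-g,\qquad b=\left\lceil\frac{e+1-(d+1)g}{d-1}\right\rceil.
\end{equation}
A smooth projective curve $C$ of genus $g$ and a line bundle $L$ of degree $e$ on $C$ determine a polynomial map
\[
\Phi\colon V=H^0(C,L)^{n+1}\longrightarrow W=H^0(C,L^d),\qquad \vec x\longmapsto F(\vec x),
\]
between vector spaces of dimensions $N$ and $r$. The zeros of $\Phi$ that globally generate $L$ give maps $C\to X$. Our first step is to show that $\Phi$ is a submersion at most globally generating tuples.

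\begin{prop}\label{prop:codim}
The set of globally generating $\vec x\in V$ at which the differential of $\Phi$ is not surjective has codimension at least $(n+1)b-r+1$ in $V$.
\end{prop}

The second step shows that a bound of this kind already forces the singularities to be terminal. It applies to any system of equations, so here $N,r,d,c$ are arbitrary positive integers.

\begin{prop}\label{prop:criterion}
Let $S$ be a smooth affine variety and $U\subset\A^N\times S$ an open subset. Let $M\subset U$ be the zero scheme of polynomials $\Phi_1,\dots,\Phi_r\in\OO(S)[z_1,\dots,z_N]$ of degree at most $d$, and let $\Sigma\subset M$ be the locus where $(\partial\Phi_i/\partial z_j)$ has rank less than $r$. Suppose that every fiber of $\Sigma\to S$ has codimension at least $dr+c+1$ in $\A^N$.

Then $M$ is a normal complete intersection of codimension $r$ in $U$, and every divisor over $M$ with center in $\Sigma$ has discrepancy at least $c$. In particular, $M$ is terminal.
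\end{prop}

The proof in \cite{GHL} counts points on infinitely many jet schemes and iterated jet schemes. This takes major and minor arcs, Weyl differencing, a shrinking lemma and a computer-assisted case analysis. Proposition~\ref{prop:criterion} removes the need for jet schemes. Because it allows parameters, it also makes a separate passage from a fixed curve to a varying one unnecessary.

To prove Proposition~\ref{prop:codim}, we bound the critical locus of $\alpha\circ\Phi$ for each linear functional $\alpha$ on $W$. Such loci were used by Pugin \cite{Pugin} and Sawin \cite{Sawin} to estimate exponential sums. The closest result is due to Hase-Liu \cite[Section 4]{HL26}. Working on $\PP^1$ in characteristic greater than $d$, he bounds them in terms of the rank of the pairing $(u,h)\mapsto\alpha(uh)$, using row reduction and a weighted degeneration. Our Lemma~\ref{lem:crit} is an estimate of the same shape, based on the same pairing. Its proof is instead a Wronskian argument, which needs characteristic zero but works in any genus. According to \cite{Mishra}, forthcoming work of Hase-Liu applies \cite{HL26} to the irreducibility and dimension of spaces of morphisms.

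It is a known principle that a variety of low degree cannot have a small non-empty locus of bad singularities. De Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM} prove a form of it for log canonical thresholds of cones, Beltrametti, H\"oring and Novelli \cite{BHN} for Fano varieties, and Olano \cite{Olano} for hypersurfaces. We follow the usual strategy of slicing down to an isolated bad point and applying a vanishing theorem. Those results are global, however, and we have no control over the tuples with base points. For this reason we use the vanishing theorem only to produce a section of an adjoint bundle, and we rule this section out by restricting it to lines.

\section{Preliminaries}

We work over $\C$. Varieties are irreducible, and the empty set has infinite codimension.

\subsection{Discrepancies, vanishing and free curves}

Let $M$ be a normal Gorenstein variety and $\pi\colon\tM\to M$ a resolution. We write
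\[
K_{\tM/M}=K_{\tM}-\pi^*K_M=\sum_E a(E)E,
\]
where $E$ runs over the exceptional prime divisors. The integer $a(E)$ is the \emph{discrepancy} of $E$, and $\pi(E)$ is its \emph{center}. The variety $M$ is \emph{terminal} (resp.\ \emph{canonical}) if all $a(E)$ are positive (resp.\ non-negative). These conditions do not depend on the resolution, and they hold if $M$ is smooth. They are local in the smooth topology \cite[Proposition 2.15]{Kol13}, so for a stack they may be checked on any smooth atlas.

We will use the following two standard results. The first is the relative Kawamata--Viehweg vanishing theorem over an affine base.

\begin{thm}[{\cite[Theorem 1-2-3]{KMM}}]\label{thm:KV}
Let $Y$ be a smooth variety with a projective morphism onto an affine variety. If $D$ is a relatively nef and relatively big divisor on $Y$, then $H^1(Y,\OO_Y(K_Y+D))=0$.
\end{thm}

\begin{thm}[{\cite[Theorem II.3.11]{Kol96}}]\label{thm:free}
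Let $Y$ be a smooth quasi-projective variety and $y\in Y$ a very general point. Then every non-constant morphism $\gamma\colon\PP^1\to Y$ with $\gamma(0)=y$ is free, that is, $\gamma^*T_Y$ is globally generated.
\end{thm}

The quasi-projective case of Theorem~\ref{thm:free} follows from the projective case by taking a smooth compactification.

\subsection{Reduction to a system of equations}

Let $\mathcal P$ be the stack of pairs $(C,L)$, where $C$ is a smooth projective curve of genus $g$ and $L$ is a line bundle of degree $e$. Deformations of such pairs are unobstructed, and $\mathcal P$ is a smooth algebraic stack of dimension $4g-4$. Pulling back $\OO_X(1)$ defines a morphism $\M\to\mathcal P$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:codim} and~\ref{prop:criterion}]
Cover $\mathcal P$ by smooth morphisms $S\to\mathcal P$ from smooth affine varieties. Each is given by a family of curves $\rho\colon\mathcal C\to S$ with a line bundle $\mathcal L$. Since $e\ge2g$, the sheaves $\rho_*\mathcal L$ and $\rho_*\mathcal L^d$ are locally free and commute with base change. After refining the cover, we may assume that they are free.

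With $N$ and $r$ as in \eqref{eq:Nrb}, the $(n+1)$-tuples $\vec x$ of sections on the fibers of $\rho$ are then parametrized by $\A^N\times S$. The globally generating tuples form an open subset $U$. The condition $F(\vec x)=0$ consists of $r$ equations of degree $d$, which define a subscheme $M\subset U$. By the universal property of projective space,
\[
M\cong\M\times_{\mathcal P}S.
\]
Hence the schemes $M$ form a smooth atlas of $\M$.

The integer $c=(n+1)b-(d+1)r$ is positive by \eqref{eq:main}. By Proposition~\ref{prop:codim}, every fiber of $\Sigma\to S$ has codimension at least
\[
(n+1)b-r+1=dr+c+1
\]
in $\A^N$. Proposition~\ref{prop:criterion} now shows that $M$ is a terminal local complete intersection of pure dimension $N-r+\dim S$. So $\M$ is a terminal local complete intersection of pure dimension $N-r+4g-4=\bar\mu$.
\end{proof}

\begin{rem}
The proof shows that every divisor centered in the singular locus has discrepancy at least $c$. If $n+1>d^3-d$, then $c$ grows linearly with $e$. Lower bounds for discrepancies beyond terminality were suggested, for much larger $n$, in \cite[Remark 6]{GHL}.
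\end{rem}

\section{Critical loci}

In this section we prove Proposition~\ref{prop:codim}. Fix $C$ and $L$. For a non-zero $\alpha\in W^\vee$, define
\[
A_\alpha=\{u\in H^0(C,L^{d-1}):\alpha(uh)=0\text{ for all }h\in H^0(C,L)\}.
\]
The differential of $\Phi$ at $\vec x$ sends $\vec h$ to $\sum_i\partial_iF(\vec x)h_i$. Therefore $\alpha$ annihilates its image exactly when $\vec x$ lies in the closed cone
\[
Z_\alpha=\{\vec x\in V:\partial_iF(\vec x)\in A_\alpha\text{ for }0\le i\le n\}.
\]
Since $X$ is smooth, the only common zero of $\partial_0F,\dots,\partial_nF$ in $\C^{n+1}$ is the origin. We use this once in each of the next two lemmas.

\begin{lem}\label{lem:A}
If $Z_\alpha$ contains a globally generating tuple, then $\dim A_\alpha\le(d-2)e+2g$.
\end{lem}

\begin{proof}
Let $\vec x$ be such a tuple. The sections $\partial_iF(\vec x)\in A_\alpha$ have no common zero on $C$, so $A_\alpha$ generates $L^{d-1}$.

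We now use the classical description of functionals as extension classes (see for instance \cite{Bertram}). Serre duality gives $W^\vee=H^1(C,\omega_C\otimes L^{-d})=\Ext^1(L^{d-1},\omega_C\otimes L^{-1})$, so $\alpha$ defines a non-split extension
\[
0\to\omega_C\otimes L^{-1}\to\mathcal E\to L^{d-1}\to0.
\]
Up to sign, the connecting map $H^0(C,L^{d-1})\to H^1(C,\omega_C\otimes L^{-1})=H^0(C,L)^\vee$ sends $u$ to the functional $h\mapsto\alpha(uh)$. Thus $A_\alpha$ is the image of $H^0(C,\mathcal E)$.

It follows that the subsheaf of $\mathcal E$ generated by its global sections surjects onto $L^{d-1}$. If this subsheaf had rank one, it would map isomorphically to $L^{d-1}$ and split the extension. So it has rank two, and there is an injection $\OO_C^2\to\mathcal E$. The cokernel is a torsion sheaf of length $\deg\mathcal E=(d-2)e+2g-2$. Hence
\[
\dim A_\alpha\le h^0(C,\mathcal E)\le2+\deg\mathcal E=(d-2)e+2g.\qedhere
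\]
\end{proof}

\begin{lem}\label{lem:crit}
If $Z_\alpha$ contains a globally generating tuple, then $Z_\alpha$ has codimension at least $(n+1)b$ in $V$.
\end{lem}

\begin{proof}
In characteristic zero, the Wronskian of a basis of $A_\alpha$ is not identically zero. Choose a point $p\in C$ at which it does not vanish. Then no non-zero element of $A_\alpha$ vanishes at $p$ to order $\dim A_\alpha$ or more.

Put $m=e+1-g-b$. By the definition of $b$ we have $(d-1)b\le e+d-1-(d+1)g$. Together with Lemma~\ref{lem:A}, this gives
\[
(d-1)m\ge(d-2)e+2g\ge\dim A_\alpha.
\]
By Riemann--Roch, the linear subspace $\Lambda=H^0(C,L(-mp))^{n+1}$ of $V$ has dimension at least $(n+1)b$.

Let $\vec x\in Z_\alpha\cap\Lambda$. Each $\partial_iF(\vec x)$ lies in $A_\alpha$ and vanishes at $p$ to order at least $(d-1)m$, so it is zero. Then $\vec x$ vanishes at every point of $C$. This shows that $Z_\alpha\cap\Lambda=\{0\}$. Every component of the cone $Z_\alpha$ passes through the origin, so it has codimension at least $\dim\Lambda$.
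\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:codim}]
The set in question is the image in $V$ of
\[
\{(\vec x,[\alpha]):\vec x\in Z_\alpha,\ \vec x\text{ globally generates}\}\subset V\times\PP^{r-1},
\]
where $\PP^{r-1}$ is the space of lines in $W^\vee$. By Lemma~\ref{lem:crit}, each non-empty fiber over $\PP^{r-1}$ has dimension at most $N-(n+1)b$. So the image has dimension at most $N-(n+1)b+r-1$.
\end{proof}

\section{A criterion for terminal singularities}

In this section we prove Proposition~\ref{prop:criterion}. As in its statement, $N,r,d,c$ are arbitrary positive integers.

\subsection{Divisors over a point}

\begin{lem}\label{lem:point}
Let $S$ be a smooth affine variety. Let $M$ be the subscheme of an open set $U\subset\A^N\times S$ defined by polynomials $\Phi_1,\dots,\Phi_r\in\OO(S)[z_1,\dots,z_N]$ of degree at most $d$, where $N\ge dr+c+1$. Suppose that $M$ is normal and Gorenstein, and canonical in a punctured neighborhood of a closed point $x$. Then every divisor over $M$ with center $x$ has discrepancy at least $c$.
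\end{lem}

\begin{proof}
Suppose that $E$ has center $x$ and $a(E)<c$. After shrinking $U$, we may assume that $M$ is irreducible and that $M\setminus\{x\}$ is canonical. Note that $\dim M\ge N-r\ge2$.

Let $Y$ be the closure of $M$ in $\PP^N\times S$. Choose a projective resolution $\pi\colon\tY\to Y$ on which $E$ appears and such that $\mathfrak m_x\OO_{\tY}=\OO_{\tY}(-G)$ for an effective divisor $G$. Then $G$ has support $\pi^{-1}(x)$, and $G\ge E$. Let $H$ be the pullback to $\tY$ of the hyperplane class of $\PP^N$.

\medskip\noindent
\emph{Step 1: $K_{\tY}+(c+1)H$ has a non-zero section $\sigma$ over $\tY\setminus G$.}

Since $S$ is affine, $\mathfrak m_x\otimes\OO_Y(1)$ is globally generated, and hence so is $\OO_{\tY}(H-G)$. The divisor $H$ is nef and big over the image of $Y$ in $S$, because $\pi$ is birational. So the same is true of
\[
D=H+c(H-G)=(c+1)H-cG.
\]
Put $\mathcal F=\pi_*\OO_{\tY}(K_{\tY}+D)$. By the Leray spectral sequence, $H^1(Y,\mathcal F)$ injects into $H^1(\tY,\OO_{\tY}(K_{\tY}+D))$. Theorem~\ref{thm:KV} therefore gives $H^1(Y,\mathcal F)=0$.

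Write $\tM=\pi^{-1}(M)$. On the open set $M\subset Y$, the projection formula gives
\[
\mathcal F|_M=\mathfrak a\otimes\omega_M(c+1),\qquad\mathfrak a=\pi_*\OO_{\tM}(K_{\tM/M}-cG).
\]
The divisor $K_{\tM/M}-cG$ is exceptional and $M$ is normal, so $\mathfrak a$ is an ideal sheaf. This divisor is effective over $M\setminus\{x\}$, while its coefficient along $E$ is at most $a(E)-c<0$. So the zero set of $\mathfrak a$ is exactly $\{x\}$.

We may therefore glue $\omega_M(c+1)$ on $M$ to $\mathcal F$ on $Y\setminus\{x\}$. The result is a coherent sheaf $\mathcal F'\supset\mathcal F$ on $Y$ such that $\mathcal F'/\mathcal F$ is non-zero and supported at $x$. Since $H^1(Y,\mathcal F)=0$, a non-zero section of this quotient lifts to a global section of $\mathcal F'$. As $\mathcal F'$ is a line bundle on $M$, the lift remains non-zero on $Y\setminus\{x\}$. There it is a section of $\mathcal F$, which is the required $\sigma$.

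\medskip\noindent
\emph{Step 2: $\sigma$ vanishes at a very general point $y\in\tY$.}

We may assume that $\pi(y)=(z,s)$ lies in $M\setminus\{x\}$ and that $\pi$ is an isomorphism over a neighborhood of this point. The coefficients of $t,\dots,t^d$ in the polynomials $\Phi_i(z+tv,s)$ are $dr$ homogeneous polynomials in $v\in\A^N$. Their common zeros form a cone of dimension at least $N-dr\ge c+1\ge2$. For each non-zero $v$ in this cone, the line in $\PP^N\times\{s\}$ through $(z,s)$ with direction $v$ has a dense open subset in $M$, and so it lies in $Y$. At most one of these lines contains $x$, and we discard it.

Parametrize the remaining lines by
\[
t\longmapsto\Bigl(z+\frac{t}{1+\lambda t}\,v,\ s\Bigr),\qquad\lambda\in\C.
\]
Distinct pairs $(v,\lambda)$ give distinct maps. We thus obtain a family of pairwise distinct morphisms $\PP^1\to Y\setminus\{x\}$ of degree one, sending $0$ to $\pi(y)$, over a smooth variety $T$ of dimension at least $c+2$. Since $\pi$ is proper, the induced rational map $T\times\PP^1\dashrightarrow\tY$ is defined outside a set of codimension at least two. It therefore becomes a morphism after shrinking $T$.

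This gives an injective morphism $T\to\Mor(\PP^1,\tY;0\mapsto y)$. Let $\gamma$ be a point of its image. The tangent space of the target at $\gamma$ is $H^0(\PP^1,\gamma^*T_{\tY}(-1))$, and $\gamma$ is free by Theorem~\ref{thm:free}. Hence
\[
c+2\le h^0(\PP^1,\gamma^*T_{\tY}(-1))=\deg\gamma^*T_{\tY}=-K_{\tY}\cdot\gamma.
\]
As $H\cdot\gamma=1$, the divisor $K_{\tY}+(c+1)H$ has negative degree on $\gamma$. The image of $\gamma$ avoids $G$, so $\gamma^*\sigma$ is regular on all of $\PP^1$ and must be zero. In particular $\sigma(y)=0$.

\medskip
Step 2 forces $\sigma=0$, which contradicts Step 1.
\end{proof}

\subsection{Slicing}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Every component of $M$ has codimension at most $r$ in $U$, and $M\setminus\Sigma$ is smooth of codimension $r$. Moreover, $\Sigma$ has codimension at least $dr+c+1\ge r+2$ in $U$. So $M$ is a complete intersection that is regular in codimension one. It is therefore normal and Gorenstein. Exceptional divisors whose center meets the smooth locus have positive discrepancy, so it remains to treat those centered in $\Sigma$.

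Suppose that some $E$ centered in $\Sigma$ has $a(E)<c$. Choose a log resolution $\pi\colon\tM\to M$ on which $E$ appears, with exceptional divisors $E_i$. Let $B\subset\Sigma$ be the union of the centers of those $E_i$ with $a(E_i)<0$. If $B$ is non-empty, replace $E$ by one of these $E_i$ whose center has the largest dimension. In either case, the center $Z=\pi(E)$ satisfies
\[
Z\subset\Sigma,\qquad a(E)<c,\qquad\dim B\le\dim Z.
\]
Let $j$ be the dimension of the image of $Z$ in $S$, and put $k=\dim Z-j$. Then $k$ is the dimension of a general non-empty fiber of $Z\to S$, so $N-k\ge dr+c+1$ by hypothesis.

Cut $S$ by $j$ general hyperplanes in an affine embedding to obtain $S'$, and cut $\A^N$ by $k$ general affine hyperplanes to obtain $\Lambda\cong\A^{N-k}$. Put
\[
M'=M\cap(\Lambda\times S'),\qquad\tM'=\pi^{-1}(M').
\]
Then $Z\cap M'$ is finite and non-empty, and $B\cap M'$ is finite. Each cut is by a general member of a base point free linear system. By Bertini's theorem and adjunction (as in \cite[Lemma 5.17]{KM}), $S'$ is smooth, $M'$ is normal and Gorenstein, $\tM'\to M'$ is a resolution, the divisor $\sum_iE_i|_{\tM'}$ is reduced, and
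\[
K_{\tM'/M'}=\sum_ia(E_i)\,E_i|_{\tM'}.
\]
In particular, $M'$ is canonical outside the finite set $B\cap M'$.

Choose $x\in Z\cap M'$. The divisor $E|_{\tM'}$ maps onto the finite set $Z\cap M'$, so one of its components has center $x$. That component has discrepancy $a(E)<c$. But $M'$ is defined in an open subset of $\Lambda\times S'$ by $r$ equations of degree at most $d$, and $\dim\Lambda\ge dr+c+1$. This contradicts Lemma~\ref{lem:point}, applied over the component of $S'$ containing the image of $x$.
\end{proof}

\begin{rem}
Proposition~\ref{prop:criterion} is sharp. For the cone in $\A^N$ over a smooth complete intersection of $r$ forms of degree $d\ge2$, the set $\Sigma$ is the vertex, and blowing it up gives discrepancy $N-dr-1$.
\end{rem}

\section{Putting everything together}

Theorem~\ref{thm:main} is now proved, and only the comparison of numerical ranges is left. In the first two cases of \eqref{eq:ranges}, the left side of \eqref{eq:main} is at least $(d^2-1)(de+d)$, which exceeds the right side. In the third case, the difference of the two sides is at least
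\[
7(e+1-3g)-3(2e+1-g)=e+4-18g>0.
\]
So Theorem~\ref{thm:main} applies in all three cases.

\begin{proof}[Proof of Corollary~\ref{cor:GHL}]
We check that the hypotheses imply \eqref{eq:ranges}. For $d\ge3$ we have $2^{d-2}\ge2$ and $4d^2-4d+3\ge d(d+1)$, so
\begin{equation}\label{eq:compare}
2^{d-2}(d-1)(4d^2-4d+3)\ge2(d^3-d).
\end{equation}

If $g=0$, then each of the three lower bounds for $n+1$ is at least $d^3-d$. For the first, use $2^{d-2}\ge d$ when $d\ge4$. For the second, use that $2^{d-1}\ge d$ and that the last factor exceeds $d+1$. For the third, use \eqref{eq:compare}.

If $g\ge1$ and $d\ge3$, then $n+1>2(d^3-d)$ by \eqref{eq:compare}. The long bracket in Table~\ref{tab:e0} is at least $(4d^2-4d-1)g\ge(d+1)g$. Its coefficient is at least $2$, and the remaining terms have a non-negative sum. Hence $e>e_0\ge2(d+1)g$.

If $g\ge1$ and $d=2$, then $n+1>11$ and $e>29g-5\ge18g-3$.
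\end{proof}

\begin{rem}\label{rem:can}
The hypotheses of \cite[Theorem 2]{GHL}, on canonical singularities, imply \eqref{eq:ranges} as well. Put $Q=2^{d-1}(d-1)(d^2-d+1)$, which is at least $2(d^3-d)$ for $d\ge3$. For $g=0$, those hypotheses require $d\ge3$ and that $n+1$ be at least $2^{d-2}d(2d+1)$, $2^{d-1}(d-1)(de+2)$ or $Q$, depending on $e$. Each of these is at least $d^3-d$. For $g\ge1$ and $d\ge3$, they imply $n+1>Q$ and $e>Qg\ge2(d+1)g$. For $g\ge1$ and $d=2$, they imply $n+1\ge7$ and $e>19g-3$. So $\M$ is terminal in that range too.
\end{rem}

\end{document}
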